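\documentclass[12pt]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\allowdisplaybreaks

\newtheorem{alphatheorem}{Theorem}
\renewcommand{\thealphatheorem}{\Alph{alphatheorem}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\VV}{\mathbb V}
\newcommand{\TT}{\mathbb T}
\newcommand{\WW}{\mathbb W}
\newcommand{\mf}{\mathfrak}
\newcommand{\mc}{\mathcal}
\newcommand{\g}{\mathfrak g}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\glnm}{\mathfrak{gl}_{n|m}}
\newcommand{\ul}{\underline{\mathfrak l}}
\newcommand{\uu}{\underline{\mathfrak u}}
\newcommand{\cO}{\mathcal O}
\newcommand{\bA}{\mathbf A}
\newcommand{\bB}{\mathbf B}
\newcommand{\bK}{\mathbf K}
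\newcommand{\bs}{\mathbf s}
\newcommand{\bw}{\mathbf w}
\newcommand{\el}{\boldsymbol{\epsilon\lambda}}
\newcommand{\sH}{\mathsf H}
\newcommand{\dc}{\text{\pounds}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Coind}{Coind}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\rad}{rad}

\begin{document}

\title[Jantzen filtrations for finite $W$-superalgebras]{Jantzen filtrations for finite $W$-superalgebras of type $A$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Cheng and Wang computed the simple characters of integer weights for finite $W$-superalgebras of type $A$ from dual canonical bases at $q=1$, and conjectured that a Jantzen filtration accounts for the parameter $q$. We prove this conjecture for Verma modules, and more generally for the standard modules of all their parabolic categories, with arbitrary complex weights. The layers of the filtration are semisimple. Along the way we prove the Jantzen conjecture for Verma modules over $\glnm$, for every Borel subalgebra and every dominant integral direction of deformation.
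\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The goal}

Kazhdan--Lusztig theory describes a Verma module over a semisimple Lie algebra at two levels. The values of the Kazhdan--Lusztig polynomials at $1$ count the composition factors. Their coefficients distribute these factors among the layers of the Jantzen filtration, which are semisimple. We refer to the second statement, proved by Beilinson and Bernstein \cite{BB93}, as the Jantzen conjecture.

For the finite $W$-superalgebras $U(\glnm,e)$, the first level was reached by Cheng and Wang \cite{CW26}. To a signed multi-partition $\el$ they attach a parabolic category of modules with integer weights, and a tensor product $P^{\el}(\VV)$ of polynomial and dual polynomial representations of $U_q(\gl_\infty)$. Their main theorem matches, at $q=1$, the standard modules $\Delta(\bA)$ with a standard basis $\{\Delta_\bA\}$ and the simple modules $L(\bA)$ with the dual canonical basis $\{L_\bA\}$. In \cite[\S1.4]{CW26} they ask for a Jantzen filtration on Verma modules, and conjecture that it yields the $q$-analogue of this theorem.

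We prove this conjecture. We also extend it to all standard modules and all parabolic Verma modules, and we remove the integrality assumption on the weights.

\subsection{The Jantzen conjecture for $\glnm$}

Fix any Borel subalgebra of $\glnm$, and label the Verma and simple modules $M(f)$, $L(f)$ by their $\rho$-shifted highest weights $f\in\C^{n+m}$. For integer $f$, let $M_f$ and $\dc_f$ be the monomial and dual canonical basis elements of the corresponding mixed tensor space. For complex $f$, these and all later basis elements are formed separately in each coset of $\Z$ in $\C$; see \S\ref{ssec:complex}. Deforming $f$ to $f+t\gamma$ gives a Jantzen filtration of $M(f)$, with layers $\gr^iM(f)$.

\begin{alphatheorem}[Theorem \ref{thm:g}]\label{thm:A}
Let $f\in\C^{n+m}$, and let $\gamma\in\Z^{n+m}$ be weakly decreasing. Let $f_1,\dots,f_p$ be the restrictions of $f$ to the level sets of $\gamma$. Then the layers $\gr^iM(f)$ are semisimple, and
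\[
\dc_{f_1}\otimes\cdots\otimes\dc_{f_p}=\sum_{g}\sum_{i\ge0}q^{-i}\,[\gr^iM(f):L(g)]\,\dc_g .
\]
\end{alphatheorem}

For strictly decreasing $\gamma$ the left side is $M_f$. In general the layers are those of the module induced from a simple highest weight module over the Levi subalgebra defined by $\gamma$. This Levi subalgebra need not be even.

\subsection{Graded character formulas}

A standard module $\Delta(\bA)$ is labeled by a multi-tableau $\bA=(A^{(1)},\dots,A^{(r)})$. List the columns of $A^{(1)}$ from left to right, then those of $A^{(2)}$, and so on. Choose integers $\gamma_1\ge\gamma_2\ge\cdots$, and add $t\gamma_j$ to the entries of the $j$th column. This deformation defines a Jantzen filtration $\Delta(\bA)=\Delta(\bA)^0\supseteq\Delta(\bA)^1\supseteq\cdots$; see \eqref{eq:JW}.

\begin{alphatheorem}[Theorem \ref{thm:W}]\label{thm:B}
Let $\bA$ be a standard multi-tableau with complex entries. The layers $\gr^i\Delta(\bA)$ are semisimple. If $\gamma_1>\gamma_2>\cdots$, then $\Delta(\bA)^i=0$ for $i\gg0$, and
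\[
\Delta_\bA=\sum_{\bB}\sum_{i\ge0}q^{-i}\,[\gr^i\Delta(\bA):L(\bB)]\,L_\bB .
\]
\end{alphatheorem}

When each $A^{(k)}$ has one row, $\Delta(\bA)$ is a Verma module and Theorem \ref{thm:B} is the conjecture of Cheng and Wang. For integer entries and $q=1$ it reduces to \cite[Theorem B]{CW26}. Theorem \ref{thm:W} also computes the layers for every weakly decreasing $\gamma$. In particular, the layers of a parabolic Verma module are given by expanding $L_{A^{(1)}}\otimes\cdots\otimes L_{A^{(r)}}$.

Our method is to compare two deformed modules by sending both to modules over one degenerate affine Hecke algebra, where the contravariant form is unique up to a scalar. For Theorem \ref{thm:A}, a Verma module over $\glnm$ and a parabolic Verma module over a large general linear Lie algebra turn out to have the same image.

Theorem \ref{thm:B} needs a second comparison. The passage from $\glnm$-modules to $W$-superalgebra modules uses the row reading $\rho(\bA)$, whereas our direction of deformation is dominant for the column reading $c(\bA)$.

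\begin{alphatheorem}[Theorems \ref{thm:g} and \ref{thm:rc}]\label{thm:C}
For standard multi-tableaux $\bA,\bB$ and the deformation above,
\[
[\gr^iM(\rho(\bA)):L(\rho(\bB))]=[\gr^iM(c(\bA)):L(c(\bB))]\qquad(i\ge0).
\]
\end{alphatheorem}

\subsection{Relations to other works}

For $m=0$ and integer weights, Theorem \ref{thm:A} follows from \cite{BB93}, and we use it as an input; see also \cite{Sha12} for parabolic Verma modules. For Lie superalgebras, a Jantzen sum formula can be found in \cite[Chapter 10]{Mus12}. Su and Zhang \cite{SZ12} determined the Jantzen layers of Kac modules, which is a special case of Theorem \ref{thm:A}. Filtrations of this kind on finite-dimensional tilting modules were recently constructed in \cite{CCSY26}. We know of no earlier determination of the layers of general Verma modules over $\glnm$.

We rely on Brundan's Kazhdan--Lusztig conjecture, proved in \cite{CLW15,BLW17}. For complex weights, the ungraded multiplicities in Verma modules are also accessible through the block equivalences of \cite{CMW13} and the Backelin functor \cite{Bac97,CCM23}. Our contribution there is the graded statement.

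Several ideas in the proof are borrowed. The functor to Hecke algebra modules is that of Arakawa and Suzuki \cite{AS98}, and Suzuki \cite{Suz98} used it to transport Jantzen filtrations in his proof of Rogawski's conjecture. Replacing the dual natural representation by a large exterior power is the combinatorial basis of super duality \cite{CLW15}. Comparing the super and classical categories through Hecke algebras is central to \cite{BLW17}. The proof of Theorem \ref{thm:C} uses the higher level Schur--Weyl duality of Brundan and Kleshchev \cite{BK08b}.

Some condition on $\gamma$ is necessary. Williamson \cite{Wil16} showed that, already for $\mf{sl}_4$, a regular non-dominant direction can give a different filtration.

\subsection{Organization}

Section \ref{sec:bases} collects the facts on dual canonical bases that we need. Theorems \ref{thm:A} and \ref{thm:C} are proved in Section \ref{sec:g}, and Theorem \ref{thm:B} in Section \ref{sec:W}.

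\section{Dual canonical bases on tensor product modules}\label{sec:bases}

In this section we define the polynomials which will count the Jantzen layers, and prove two compatibilities between them. The conventions for quantum groups are those of \cite[Section 2]{CW26}.

\subsection{Tensor modules}

Let $\VV^+$ be the natural $U_q(\gl_\infty)$-module and $\VV^-$ its restricted dual, with bases $\{v^\pm_a\}_{a\in\Z}$. Let $\bs=(s_1,\dots,s_{n+m})$ be a sequence of $n$ pluses and $m$ minuses. The space $\TT^\bs=\VV^{s_1}\otimes\cdots\otimes\VV^{s_{n+m}}$ has a monomial basis $\{M_f\mid f\in\Z^{n+m}\}$. Its completion along the Bruhat order $\prec$ has a bar involution, and $\dc_f$ is the unique bar-invariant element of $M_f+\sum_{g\prec f}q^{-1}\Z[q^{-1}]M_g$. Bar involutions on tensor products are defined by the quasi-$R$-matrix. Hence a tensor product of homomorphisms commuting with bar again commutes with bar.

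Call $\gamma\in\Z^{n+m}$ \emph{dominant} if it is weakly decreasing. Its level sets then cut $f$ into consecutive pieces $f_1,\dots,f_p$, and we define $d^\gamma_{fg}\in\Z[q^{-1}]$ by
\begin{equation}\label{eq:d}
\dc^\gamma_f:=\dc_{f_1}\otimes\cdots\otimes\dc_{f_p}=\sum_g d^\gamma_{fg}\,\dc_g .
\end{equation}

Let $I\subset\Z$ be a finite interval with $|I|\ge2$, and let $f\in I^{n+m}$. Form $f'$ by replacing each entry $a$ of sign $-$ with the decreasing list of the elements of $I\setminus\{a\}$. Form $\gamma'$ by repeating the corresponding entries of $\gamma$. All entries of $f'$ are given the sign $+$.

\begin{lem}\label{lem:hole}
We have $d^\gamma_{fg}=d^{\gamma'}_{f'g'}$ for $f,g\in I^{n+m}$.
\end{lem}

\begin{proof}
The set $I^{n+m}$ is convex for the Bruhat order, and the transition matrices between monomial and dual canonical bases restrict on it to those for $U_q(\mf{sl}_I)$; see \cite[Section 3]{CLW15} or \cite{BLW17}. So we may work over $U_q(\mf{sl}_I)$. There $\VV_I^-\cong\wedge^{|I|-1}\VV_I^+$, with $v_a^-$ going to the bar-invariant $q$-wedge of the $v_b^+$ for $b\ne a$. We obtain an embedding of $\TT^\bs_I$ into a tensor power of $\VV_I^+$ which commutes with bar. It sends $M_g$ to $M_{g'}$ plus a $q^{-1}\Z[q^{-1}]$-combination of monomials. Hence it sends $\dc_g$ to $\dc_{g'}$, and $\dc_f^\gamma$ to $\dc_{f'}^{\gamma'}$.
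\end{proof}

\subsection{Tableaux}\label{ssec:tab}

A signed multi-partition $\el$ consists of partitions $\lambda^{(1)},\dots,\lambda^{(r)}$ and signs $\epsilon_1,\dots,\epsilon_r$. Draw each $\lambda^{(k)}$ as a left-justified pyramid with its longest row at the bottom. Stack the pyramids from top to bottom, and give the boxes of $\lambda^{(k)}$ the sign $\epsilon_k$. We assume that $n$ boxes have sign $+$ and $m$ have sign $-$. A \emph{column} always means a column of a single pyramid.

A \emph{tableau} $\bA=(A^{(1)},\dots,A^{(r)})$ is a filling of all boxes, for now by integers. Its row reading $\rho(\bA)$ goes along the rows from left to right, starting at the top. Its column reading $c(\bA)$ goes down the columns from left to right, one pyramid at a time. Both readings have the same sign sequence $\bs$. We call $\bA$ \emph{anti-dominant} if the rows of each $\epsilon_kA^{(k)}$ weakly increase, and \emph{column-strict} if the columns of each $\epsilon_kA^{(k)}$ strictly decrease downwards. It is \emph{standard} if it is both. We apply the word anti-dominant to $\rho(\bA)$ as well.

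We recall some constructions from \cite{Bru06} and \cite[\S\S2.4--2.8]{CW26}. Let $\pi:\TT^\bs\to S^{\el}(\VV)$ be the projection onto the tensor product of the $q$-symmetric powers given by the rows. The dual canonical basis $\{L_\bB\}$ of the completed target satisfies
\begin{equation}\label{eq:pi}
\pi(\dc_{\rho(\bB)})=L_\bB\ \text{ if $\bB$ is anti-dominant},\qquad \pi(\dc_{\rho(\bB)})=0\ \text{ otherwise}.
\end{equation}
The tensor product of the $q$-exterior powers given by the columns is a submodule of $\TT^\bs$. It has a basis of $q$-wedges $\mc K_\bB$, for column-strict $\bB$, and its dual canonical basis is $\{\dc_{c(\bB)}\}$. There is a homomorphism $\xi=\bigotimes_k\xi_{\lambda^{(k)}}$ from this module onto $P^{\el}(\VV)\subseteq S^{\el}(\VV)$ such that
\begin{equation}\label{eq:xi1}
\xi(\mc K_\bB)=\sum_\sigma\sgn(\sigma)\,\pi(M_{\rho(\sigma\bB)})\qquad\text{at }q=1,
\end{equation}
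where $\sigma$ runs over the permutations of boxes preserving each column. For standard $\bB$, the elements $\Delta_\bB=\xi(\mc K_\bB)$ form the standard basis of $P^{\el}(\VV)$. By \cite[Theorem A]{CW26}, $L_\bB$ is then the unique bar-invariant element of $\Delta_\bB+\Lambda$, where $\Lambda$ is the completed $q^{-1}\Z[q^{-1}]$-span of the standard basis.

\begin{lem}\label{lem:xi}
Let $\bB$ be column-strict. Then $\xi(\dc_{c(\bB)})=L_\bB$ if $\bB$ is standard, and $\xi(\dc_{c(\bB)})=0$ otherwise.
\end{lem}

\begin{proof}
For $r=1$ this is \cite[Theorem 26]{Bru06}. That case shows that $\xi$ commutes with bar, and that $\xi(\mc K_\bB)\in\Lambda$ for non-standard $\bB$. So $\xi(\dc_{c(\bB)})$ is bar-invariant and lies in $\Delta_\bB+\Lambda$ or in $\Lambda$, respectively. The only bar-invariant element of $\Lambda$ is $0$.
\end{proof}

An integer tableau $\gamma$ is \emph{admissible} if it is constant on each column and $c(\gamma)$ is dominant. For such $\gamma$ and standard $\bA,\bB$, put $d^\gamma_{\bA\bB}=d^{c(\gamma)}_{c(\bA),c(\bB)}$. Applying $\xi$ to \eqref{eq:d} gives
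\begin{equation}\label{eq:two}
\sum_{\bB}d^\gamma_{\bA\bB}L_\bB=
\begin{cases}
\Delta_\bA&\text{if the level sets of $\gamma$ are the columns},\\
L_{A^{(1)}}\otimes\cdots\otimes L_{A^{(r)}}&\text{if they are the pyramids}.
\end{cases}
\end{equation}

\subsection{Complex entries}\label{ssec:complex}

Fix representatives $z$ for $\C/\Z$, including $0$. For $f\in\C^{n+m}$, let $f^z$ be the subsequence of entries lying in $z+\Z$, with $z$ subtracted from each. Let $\bs^z$ and $\gamma^z$ be the matching subsequences of $\bs$ and $\gamma$. We define $M_f=\bigotimes_zM_{f^z}$ and $\dc_f=\bigotimes_z\dc_{f^z}$ as outer tensor products, with one quantum group for each $z$. Accordingly,
\[
d^\gamma_{fg}=\prod_z d^{\gamma^z}_{f^zg^z}\ \text{ if } g\in f+\Z^{n+m},\qquad d^\gamma_{fg}=0\ \text{ otherwise}.
\]
A complex tableau is anti-dominant if in each row the entries from each coset satisfy the condition above. It is standard if each column lies in one coset and, for each $z$, the columns lying in $z+\Z$ form a standard tableau $\bA^z$ after subtracting $z$. We put $\Delta_\bA=\bigotimes_z\Delta_{\bA^z}$ and $L_\bA=\bigotimes_zL_{\bA^z}$. Formulas \eqref{eq:pi}--\eqref{eq:two} remain valid, coset by coset.

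\section{Jantzen filtrations for $\glnm$}\label{sec:g}

In this section we prove Theorems \ref{thm:A} and \ref{thm:C}. After stating them precisely we set up the Arakawa--Suzuki functors. We then treat integer weights, and finally complex weights.

\subsection{Deformed Verma modules}

Let $V$ be a superspace with basis $v_1,\dots,v_{n+m}$, where $v_i$ is even if $s_i=+$ and odd if $s_i=-$. Let $\g=\gl(V)$, and let $\mf b=\mf h\oplus\mf n$ be the upper triangular Borel subalgebra. A label $f\in\C^{n+m}$ stands for the weight $\mu_f=\sum_i\mu_i\varepsilon_i$ given by
\begin{equation}\label{eq:label}
f(i)=s_i\mu_i-\sum_{j<i}s_j+\frac{1-s_i}2 .
\end{equation}
Two labels have the same central character if and only if the formal sums $\sum_is_i\delta_{f(i)}$ agree \cite[\S2.2]{CW12}. Weights are compared in the dominance order of $\mf b$.

We work in the part $\cO$ of the BGG category with weights in one coset of $\bigoplus_i\Z\varepsilon_i$, and fix the parity of a weight space as a function of its weight. Objects of $\cO$ have finite length. For integer labels, the theorem of \cite{CLW15,BLW17} says that $[M(f)]\mapsto M_f$ sends $[L(f)]$ to $\dc_f$ at $q=1$.

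Put $R=\C[[t]]$. For a free $R$-module $X_R$ with a symmetric form, put $X=X_R/tX_R$ and
\[
X_R^i=\{x\in X_R\mid\langle x,X_R\rangle\subseteq t^iR\}.
\]
Let $X^i$ be the image of $X_R^i$ in $X$, and put $\gr^iX=X^i/X^{i+1}$ and $X^\infty=\bigcap_iX^i$. A surjection preserving the forms induces isomorphisms on all layers.

For any $\gamma\in\Z^{n+m}$, let $M_R(f)$ be the Verma module over $R$ with label $f+t\gamma$. The transposition $E_{ij}\mapsto E_{ji}$ extends to an anti-involution of the associative algebra $U(\g)$, without signs. So $M_R(f)$ has a symmetric contravariant form, which we normalize to be $1$ on the generator. This defines the Jantzen filtration of $M(f)$ in the direction $\gamma$, and $\gr^0M(f)=L(f)$. We write $^\vee$ for contravariant duals.

Suppose that $\gamma$ is dominant, with Levi subalgebra $\mf l_\gamma$. Then $M(f)/M(f)^\infty$ is the module parabolically induced from the simple $\mf l_\gamma$-module of highest weight $\mu_f$. Indeed, the form descends to the deformation of this induced module. Over $\C((t))$, the Casimir element shows that the weight of a singular vector differs from the highest weight by a sum of roots of $\mf l_\gamma$. So the descended form is non-degenerate.

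\begin{thm}\label{thm:g}
Let $f\in\C^{n+m}$ and let $\gamma$ be dominant. The layers $\gr^iM(f)$ are semisimple, and $\sum_iq^{-i}[\gr^iM(f):L(g)]=d^\gamma_{fg}$ for all $g$.
\end{thm}

Given $\el$, let $\overline\cO$ be the Serre quotient of $\cO$ which kills the $L(g)$ with $g$ not anti-dominant.

\begin{thm}\label{thm:rc}
Let $\bA$ be a standard complex tableau and let $\gamma$ be admissible. The layers of $M(\rho(\bA))$ in the direction $\rho(\gamma)$ are semisimple in $\overline\cO$, and there
\[
\sum_iq^{-i}[\gr^iM(\rho(\bA))]=\sum_{\bB\ \mathrm{standard}}d^\gamma_{\bA\bB}\,[L(\rho(\bB))].
\]
\end{thm}

Theorem \ref{thm:g} is the case of Theorem \ref{thm:rc} in which every pyramid is a single box. In general $\rho(\gamma)$ is not dominant.

\subsection{The theorem of Beilinson and Bernstein}

\begin{prop}\label{prop:BB}
Theorem \ref{thm:g} holds for $m=0$ and $f\in\Z^n$.
\end{prop}

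\begin{proof}
This is due to \cite{BB93}. Since it is usually stated for regular $\gamma$, we explain how the general case follows from that paper.

Let $G=GL_n$, and let $B\supset U$ be the Borel subgroup and its unipotent radical. For $w\in\mf S_n$, let $i_w:BwB/U\hookrightarrow G/U$ be the inclusion and $\mathrm{IC}_w$ the intermediate extension of the structure sheaf $\mathbf 1$. Let $f_0$ be the weakly increasing rearrangement of $f$. Localization gives an exact functor $F$ from monodromic $D$-modules on $G/U$ to $\g$-modules. It sends $i_{w!}\mathbf 1$ to $M(wf_0)$ and $i_{w*}\mathbf 1$ to $M(wf_0)^\vee$. It sends $\mathrm{IC}_w$ to $L(wf_0)$ if $w$ is shortest in $w\,\mathrm{Stab}(f_0)$, and to $0$ otherwise.

Take the shortest $w$ with $wf_0=f$, and let $Y$ be the closure of $BwB/U$. Let $v$ be a highest weight vector in the simple $G$-module of highest weight $\gamma$. For $gU\in Y$, let $\varphi(gU)$ be the coefficient of the extremal vector $w^{-1}v$ in $g^{-1}v$. This is a regular function on $Y$. Its non-vanishing locus $j:Y^\circ\hookrightarrow Y$ is the union of the cells of $Y$ indexed by $\mf S_\gamma w$, where $\mf S_\gamma$ is the stabilizer of $\gamma$.

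The function $\varphi$ is an eigenfunction of weight $\pm\gamma$ for the left torus action. So, up to the sign of $t$, the functor $F$ takes $i_{w!}\varphi^t\to i_{w*}\varphi^t$ to a map $M_R(f)\to M_R(f)^\vee$. This map is nonzero modulo $t$, and hence is a unit multiple of the contravariant form. Put $\mc M=j^*\mathrm{IC}_w$. As $j$ is affine, the map of $D$-modules factors as
\[
i_{w!}\varphi^t\twoheadrightarrow j_!(\varphi^t\mc M)\longrightarrow j_*(\varphi^t\mc M)\hookrightarrow i_{w*}\varphi^t ,
\]
and the last arrow is still injective modulo $t$. Thus $\gr^iM(f)$ is the image under $F$ of the $i$th layer of the filtration of $j_!\mc M$ defined by the middle arrow. By Gabber's theorem \cite[\S5.1]{BB93}, for $\mc M$ pure of weight $0$ this layer is the weight $-i$ subquotient of $j_!\mc M$. In particular it is semisimple.

Identify the mixed Grothendieck group with the Hecke algebra of $\mf S_n$. Then $i_{u!}\mathbf 1$ has class $H_u$, the sheaf $\mathrm{IC}_u$ has as its class the Kazhdan--Lusztig element $C_u\in H_u+\sum_{u'}q^{-1}\Z[q^{-1}]H_{u'}$, and $q^{-1}$ lowers weights by one. Write $w=xy$ with $x\in\mf S_\gamma$ and $y$ shortest in $\mf S_\gamma w$. The variety $Y^\circ$ fibers smoothly over the Schubert variety of $x$ for the Levi subgroup, so $j_!\mc M$ has class $C_xH_y$. By Schur--Jimbo duality \cite{FKK98,Bru06}, the map $H_u\mapsto M_{f_0}H_{u^{-1}}$ sends $C_u$ to $\dc_{uf_0}$ if $F(\mathrm{IC}_u)\neq0$, and to $0$ otherwise. The same fact for $\mf S_\gamma$ shows that it sends $C_xH_y$ to $M_{yf_0}C_{x^{-1}}=\dc_f^\gamma$.
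\end{proof}

\subsection{Degenerate affine Hecke algebras}\label{ssec:H}

Let $\sH_d$ be the algebra generated by $\C\mf S_d$ and commuting elements $x_1,\dots,x_d$. The relations are $x_{a+1}=\sigma_ax_a\sigma_a+\sigma_a$ and $\sigma_ax_b=x_b\sigma_a$ for $b\ne a,a+1$, where $\sigma_a=(a,a+1)$. Contravariant forms refer to the anti-involution fixing all $x_a$ and $\sigma_a$. We write $\times$ for the induction product. We write $Z[u]$ for the module obtained from $Z$ by extending scalars and adding $u$ to every $x_a$.

The \emph{words} of a module are the generalized eigenvalues of $(x_1,\dots,x_d)$. Counted with multiplicity, they determine its class in the Grothendieck group. The words of $X\times Y$ are the shuffles of those of $X$ and $Y$; see \cite[\S5.3]{Kle05}.

The intertwiner $\sigma_a(x_a-x_{a+1})+1$ has square $1-(x_a-x_{a+1})^2$. So it acts invertibly when it exchanges letters from different cosets of $\Z$. This has two standard consequences, valid over a field of characteristic zero, and over $R$ with letters read modulo $t$.
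\begin{enumerate}
\item[(H1)] If no letter of $X$ differs from a letter of $Y$ by an integer, then $X\times Y\cong Y\times X$.
\item[(H2)] Order the cosets, and consider modules whose words have $d_z$ letters in $z+\Z$ for each $z$. Let $\mathsf eX$ be the sum of the generalized eigenspaces whose words are sorted by coset. Then $\mathsf e$ is an equivalence onto the corresponding category of $\bigotimes_z\sH_{d_z}$-modules, and induction is its inverse.
\end{enumerate}

For $b-a\in\Z_{\ge0}$, let $Z^+(a,b)$ be the one-dimensional module with word $(a,a+1,\dots,b-1)$. For $a-b\in\Z_{\ge0}$, let $Z^-(a,b)$ be the one-dimensional module with word $(a-1,a-2,\dots,b)$. We call these modules \emph{segments}. A segment of negative length is zero.

\begin{lem}\label{lem:form}
Let $\sH$ be a tensor product of algebras $\sH_d$. Let $X_R\to Y_R$ be a surjection of $\sH\otimes R$-modules which are free of finite rank over $R$. Suppose that both carry symmetric contravariant forms which are nonzero modulo $t$. If $X$ has a simple head $D$ and $[X:D]=1$, then $\gr^iX\cong\gr^iY$ for all $i$.
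\end{lem}

\begin{proof}
The contravariant forms on $X_R$ make up a free $R$-module, whose reduction embeds in $\Hom_\sH(X,X^\vee)$. The modules $X$ and $X^\vee$ have the same words, so this space has dimension at most $[X^\vee:D]=1$. Hence the form pulled back from $Y_R$ is a unit multiple of the given form on $X_R$.
\end{proof}

\subsection{Arakawa--Suzuki functors}

Let $\Omega=\sum_{i,j}s_jE_{ij}\otimes E_{ji}$. For a $\g$-module $M$, number the factors of $M\otimes V^{\otimes d}$ by $0,\dots,d$. Then $\sH_d$ acts by $\g$-endomorphisms, with $\sigma_a=\Omega_{a,a+1}$ the signed flip and $x_a=\sum_{0\le b<a}\Omega_{ba}$.

Let $V=V_1\oplus\cdots\oplus V_p$, where each block $V_j$ is spanned by consecutive basis vectors of the same parity. Put $\mf k=\bigoplus_j\gl(V_j)$ and $\mf q=\mf k+\mf b$, and let $\mf v^-$ be the nilradical of the opposite parabolic subalgebra. Let $\cO^{\mf q}\subseteq\cO$ be the parabolic category, with parabolic Verma modules $N(f)$. If $\gamma$ is constant on each block, then $M_R(f)$ maps onto a deformation $N_R(f)$ of $N(f)$. The form descends, so $N(f)$ and $M(f)$ have the same layers.

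Call $\kappa$ \emph{$\mf q$-maximal} if $L(\kappa)\in\cO^{\mf q}$ and no $L(h)\in\cO^{\mf q}$ with the same central character has $\mu_h>\mu_\kappa$. For such $\kappa$ and $M\in\cO^{\mf q}$, take the summand of $M\otimes V^{\otimes d}$ with the generalized central character of $\kappa$, and let $\Phi M$ be its $\mu_\kappa$-weight space. This is an exact functor to finite-dimensional $\sH_d$-modules. By maximality $N(\kappa)$ is projective in $\cO^{\mf q}$, and
\begin{equation}\label{eq:Phi}
\Hom_\g(N(\kappa),M\otimes V^{\otimes d})\cong\Phi M\cong H_0(\mf n^-,M\otimes V^{\otimes d})_{\mu_\kappa}.
\end{equation}

As $R$ is complete, the definition of $\Phi$ and the second isomorphism apply to $N_R(f)$, with weights and central characters read modulo $t$. Make the basis of $V$ orthonormal. The product form on $N_R(f)\otimes V^{\otimes d}$ is contravariant for $\g$ and for $\sH_d$, and $\Phi N_R(f)$ is an orthogonal direct summand. Hence
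\begin{equation}\label{eq:grPhi}
\gr^i\Phi N(f)\cong\Phi\gr^iN(f).
\end{equation}
In particular, the form on $\Phi N_R(f)$ is nonzero modulo $t$ exactly when $\Phi L(f)\ne0$. Note that $\Phi N(f)=0$ unless $d=\sum_is_i(\kappa(i)-f(i))$. We always choose $d$ in this way.

\begin{lem}\label{lem:ind}
Let $f_j,\kappa_j$ be the restrictions of $f,\kappa$ to the $j$th block, and let $\gamma_j$ be the value of $\gamma$ there. Let $Z_j$ be the image of the finite-dimensional $\gl(V_j)$-module $L(f_j)$ under the functor attached to $\kappa_j$. Then
\[
\Phi N_R(f)\cong Z_1[t\gamma_1]\times\cdots\times Z_p[t\gamma_p].
\]
\end{lem}

\begin{proof}
We follow the computation of \cite{AS98}. Let $E$ be the deformed $\mf k$-module from which $N_R(f)$ is induced. The tensor identity gives $H_0(\mf v^-,N_R(f)\otimes V^{\otimes d})\cong E\otimes V^{\otimes d}$. By \eqref{eq:Phi}, $\Phi N_R(f)$ is the multiplicity space in it of the simple $\mf k$-module of highest weight $\mu_\kappa$. The center of $\mf k$ prescribes the number $d_j$ of tensor factors from $V_j$. So, as an $\mf S_d$-module, $\Phi N_R(f)$ is induced from the multiplicity space in $E\otimes V_1^{\otimes d_1}\otimes\cdots\otimes V_p^{\otimes d_p}$.

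We compute $x_a$ on this subspace, for a position $a$ occupied by $V_j$. The terms of $\Omega_{0a}$ whose first factor is in the nilradical of $\mf q$ act by zero. In the coinvariants, an element of $\mf v^-$ acting on factor $0$ can be replaced by minus its action on the factors $1,\dots,d$. Therefore
\[
\Omega_{0a}\equiv\Omega^{\mf k}_{0a}-\sum_{b=1}^{d_1+\dots+d_{j-1}}\Omega_{ba}-\operatorname{sdim}(V_1\oplus\cdots\oplus V_{j-1}),
\]
where $\Omega^{\mf k}$ is the part of $\Omega$ in $\mf k\otimes\mf k$. Thus $x_a$ preserves the subspace, and acts as the corresponding generator for $\gl(V_j)$ minus the displayed superdimension. This constant is absorbed by the labeling \eqref{eq:label}. The deformation adds $t\gamma_j$.
\end{proof}

For $\mf q=\mf b$, the lemma reads
\begin{equation}\label{eq:seg}
\Phi M_R(f)\cong Z^{s_1}(f(1),\kappa(1))[t\gamma_1]\times\cdots\times Z^{s_{n+m}}(f(n+m),\kappa(n+m))[t\gamma_{n+m}].
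\end{equation}
We write $\bw(f)$ for the concatenation of the words of these segments at $t=0$. It is a word of $\Phi M(f)$.

\subsection{A quotient functor}\label{ssec:kappa}

Fix $\el$ and a tableau $\bA$. Define a tableau $\bK$ as follows. If a box lies in the $k$th pyramid and in the $a$th row from the top, and its entry in $\bA$ lies in $z+\Z$, then its entry in $\bK$ is
\[
z+\epsilon_k(D_k-a),\qquad\text{where } D_1\gg D_2\gg\cdots\gg D_r\gg0\text{ are integers}.
\]
Each argument below applies Lemma \ref{lem:word} to finitely many labels, which do not depend on $\bK$. We choose $D_r$ and the gaps $D_k-D_{k+1}$ large compared with the number of rows and the entries of these labels. In particular, all their segments have positive length.

Put $\kappa=\rho(\bK)$. It is typical, since entries of opposite signs are distinct. So a label $h\in\kappa+\Z^{n+m}$ with the same central character arises by permuting entries of equal sign and coset. Along such entries $s_i\kappa(i)$ weakly decreases, whence $\mu_h\le\mu_\kappa$. Thus $\kappa$ is $\mf b$-maximal. From now on $\Phi$ denotes the functor on $\cO$ attached to this $\kappa$.

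\begin{lem}\label{lem:word}
If $g$ is anti-dominant and $\mu_h<\mu_g$, then $\bw(g)$ is not a word of $\Phi M(h)$. Moreover, $\Phi L(g)\ne0$ if and only if $g$ is anti-dominant.
\end{lem}

\begin{proof}
Suppose that $\mu_h\le\mu_g$ and that $\bw(g)$ is a shuffle of the segments of $h$. By the choice of $\bK$, the last letter of a segment in one row does not occur in the segments of later rows. So the segments of $h$ from the first $a$ rows must lie within the initial part of $\bw(g)$ belonging to those rows. As $\mu_h\le\mu_g$, their total length is at least the length of that part, and so they fill it. This holds for every $a$. Hence in each row the segments of $g$ and of $h$ have the same multiset of letters, and $h$ is a row permutation of $g$. If $g$ is anti-dominant, this gives $\mu_h\ge\mu_g$, so $h=g$.

Applying this to the composition factors of $M(g)$, we see that $\bw(g)$ is a word of $\Phi L(g)$ for anti-dominant $g$. Otherwise, let $g^-\in g+\Z^{n+m}$ be the anti-dominant row permutation of $g$. Then $M(g^-)$ is a proper submodule of $M(g)$, and by \eqref{eq:seg} their images have the same dimension. So $\Phi L(g)=0$.
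\end{proof}

\begin{prop}\label{prop:quot}
The functor $\Phi$ identifies $\cO/\ker\Phi$ with the category of finite-dimensional modules over a quotient algebra of $\sH_d$.
\end{prop}

\begin{proof}
Put $P=M(\kappa)$ and $Q=P\otimes(V^*)^{\otimes d}$. Then $Q$ is projective and $\Phi\cong\Hom_\g(Q,-)$. Under this adjunction the permutations correspond to permutations. Expressing $\Omega$ through Casimir elements shows that $\Omega_{01}$ on $Q$ corresponds to $-x_d$ plus a scalar. So it suffices to prove that $\mf S_d$ and $\Omega_{01}$ generate $\End_\g(Q)$.

Let $\mc L$ be the ad-finite part of $\End_\C(P)$. We claim that $U(\g)\to\mc L$ is a split surjection of adjoint modules; compare Gorelik \cite{Gor02}. Write $\g=\g_{-1}\oplus\g_0\oplus\g_1$, with $\g_0$ the even part. By typicality, odd reflections do not change $P$. So $P=\wedge\g_{-1}\otimes P_0$ is induced from a Verma module $P_0$ over $\g_0$. Let $y_\pm$ span the top exterior power of $\g_{\pm1}$. Again by typicality, $y_+y_-$ acts as a nonzero multiple of the projection $P\to P_0$. Every nonzero submodule of $P$ meets $y_-P_0$, and hence meets $P_0$. So the natural map $P\to\Coind_{\g_0+\g_{-1}}^\g P_0$ is injective, and it is bijective by comparing characters. Let $\mc L_0$ be the ad-finite part of $\End_\C(P_0)$. The two descriptions of $P$ give
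\[
\mc L=\wedge\g_{-1}\cdot\mc L_0\,y_+y_-\cdot\wedge\g_1,\qquad \mc L\cong\Coind_{\g_0}^\g\mc L_0\cong\Ind_{\g_0}^\g\mc L_0 .
\]
Since $U(\g_0)\to\mc L_0$ is onto \cite{Jan83}, the first formula shows that $U(\g)\to\mc L$ is onto. The second shows that it splits.

It follows that $(U(\g)\otimes\End(V^*)^{\otimes d})^\g$ maps onto $(\mc L\otimes\End(V^*)^{\otimes d})^\g=\End_\g(Q)$. By Schur--Sergeev duality \cite[Chapter 3]{CW12}, the invariants in $S^k(\g)\otimes\End(V^*)^{\otimes d}$ are spanned by the images of the elements of $\mf S_{k+d}$. Each such image is the leading term of a product of central elements of $U(\g)$, elements $\Omega_{0a}$, and an element of $\mf S_d$. Induction on the PBW degree $k$ finishes the proof, since the center acts on $P$ by scalars.
\end{proof}

Consequently, for the anti-dominant labels $g$ under consideration, the modules $\Phi L(g)$ are simple and pairwise non-isomorphic. Also $\Phi M(g)$ has simple head $\Phi L(g)$, occurring once. Finally, a subquotient $X$ of $M(g)$ is semisimple in $\overline\cO$ if and only if $\Phi X$ is semisimple.

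\subsection{From $\glnm$ to a Lie algebra}

\begin{proof}[Proof of Theorem \ref{thm:g} for integer $f$]
Take every pyramid to be a single box, so that every label is anti-dominant. Let $S$ be the set of labels of composition factors of $M(f)$. Let $S^+$ be the set of labels of composition factors of the $M(g)$ with $g\in S$. Choose $\kappa$ as in \S\ref{ssec:kappa}. Then choose an interval $I$ containing the entries of $\kappa$ and of all labels in $S^+$.

Replace each odd basis vector of $V$ by a block of $|I|-1$ even ones, and let each even basis vector be a block. This gives a general linear Lie algebra $\g'$ with a parabolic subalgebra $\mf q'$. Let $g\in I^{n+m}$. A simple module in $\cO^{\mf q'}$ with the central character of $g'$ has the form $L(h')$, where $h\in I^{n+m}$ has the central character of $g$. Summing coordinates over each block takes $\mu_{h'}-\mu_{g'}$ to $\mu_h-\mu_g$. It follows that $\kappa'$ is $\mf q'$-maximal. Let $\Phi'$ be the functor attached to it. Lemma \ref{lem:hole}, for a strictly decreasing direction and $q=1$, gives
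\begin{equation}\label{eq:ungr}
[N(g'):L(h')]=[M(g):L(h)]\qquad(g,h\in I^{n+m}).
\end{equation}

Consider a new block, with labels $I\setminus\{a\}$ in $g'$ and $I\setminus\{b\}$ in $\kappa'$, where $b<a$. By Pieri's rule, the words of its module $Z_j$ record the ways of passing from the first set to the second by raising one entry at a time, keeping the entries distinct. Raising $u$ to $u+1$ contributes the letter $u$. The only way is to raise $a-1,a-2,\dots,b$ in turn. So $Z_j\cong Z^-(a,b)$. Lemma \ref{lem:ind} and \eqref{eq:seg} now give
\begin{equation}\label{eq:same}
\Phi M_R(g)\cong\Phi'N_R(g')\qquad(g\in S^+),
\end{equation}
where the directions are $\gamma$ and $\gamma'$.

Let $g\in S$. By \eqref{eq:ungr}, a composition factor of $N(g')$ other than its head is $L(h')$ with $h\in S^+$ and $\mu_h<\mu_g$. By \eqref{eq:same} and Lemma \ref{lem:word}, $\bw(g)$ is not a word of $\Phi'L(h')$. Hence $\Phi'L(g')\ne0$, and the forms on both sides of \eqref{eq:same} are nonzero modulo $t$. Lemma \ref{lem:form} and \eqref{eq:grPhi} yield
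\[
\Phi\gr^iM(g)\cong\Phi'\gr^iN(g')\qquad(g\in S,\ i\ge0).
\]
For $i=0$ this says that $\Phi L(g)\cong\Phi'L(g')$. Now take $g=f$. By Proposition \ref{prop:BB} and Lemma \ref{lem:hole}, $\gr^iN(f')$ is semisimple, and the multiplicity of $L(h')$ in it is the coefficient of $q^{-i}$ in $d^\gamma_{fh}$. Only $h\in S$ occur, by \eqref{eq:ungr}. Proposition \ref{prop:quot} transfers this decomposition to $\gr^iM(f)$. Since $I$ can be taken arbitrarily large, the multiplicity formula holds for every $h$.
\end{proof}

\begin{rem}\label{rem:rad}
For integer $f$ and strictly decreasing $\gamma$, we have $M(f)^i=\rad^iM(f)$. Indeed, semisimplicity of the layers gives $\rad^iM(f)\subseteq M(f)^i$. By \cite{BLW17}, $\cO$ has a Koszul graded lift with graded decomposition numbers $d^\gamma_{fg}$. The radical layers of $M(f)$ are its graded pieces \cite[Proposition 2.4.1]{BGS96}. So the two submodules have the same length.
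\end{rem}

\subsection{From rows to columns}

\begin{proof}[Proof of Theorem \ref{thm:rc} for integer $\bA$]
Let $\mf q$ be the parabolic subalgebra whose blocks are the columns, in the column reading. The simple objects of $\cO^{\mf q}$ are the $L(c(\bB))$ with $\bB$ column-strict.

The label $c(\bK)$ is $\mf q$-maximal. To see this, suppose that $c(\bB)$ has the same central character and $\mu_{c(\bB)}\ge\mu_{c(\bK)}$. Then $\bB$ is a sign-preserving rearrangement of $\bK$. Comparing the sums of the entries one pyramid at a time shows that $B^{(k)}$ and $K^{(k)}$ have the same entries for each $k$. A column-strict tableau with constant rows is the only column-strict tableau with its shape and entries, so $\bB=\bK$. Let $\Phi^c$ be the functor on $\cO^{\mf q}$ attached to $c(\bK)$.

\emph{Step 1. For column-strict $\bB$, we have $[\Phi^cL(c(\bB))]=[\Phi L(\rho(\bB))]$ if $\bB$ is standard, and $\Phi^cL(c(\bB))=0$ otherwise.}

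By \eqref{eq:seg}, the rule $\pi(M_h)\mapsto[\Phi M(h)]$ defines a linear map $\phi$ on $S^{\el}(\VV)$ at $q=1$. It vanishes on all but finitely many monomials, so it extends to the completion. By \eqref{eq:pi}, it sends $L_\bB$ to $[\Phi L(\rho(\bB))]$. Apply Lemma \ref{lem:ind}, and then Weyl's character formula in each column. This gives
\[
[\Phi^cN(c(\bB))]=\sum_\sigma\sgn(\sigma)[\Phi M(\rho(\sigma\bB))]=\phi\,\xi(\mc K_\bB),
\]
by \eqref{eq:xi1}. The functor $\Phi^c$ kills all but finitely many parabolic Verma modules. Hence $[\Phi^cL(c(\bB))]=\phi\,\xi(\dc_{c(\bB)})$, and Lemma \ref{lem:xi} proves the claim.

\emph{Step 2. There is a surjection $\Phi M_R(\rho(\bA))\to\Phi^cN_R(c(\bA))$.}

By Lemma \ref{lem:ind}, both sides are induction products with one factor for each pyramid. So we may assume $r=1$. Put $X=\Phi M(\rho(\bA))$ and $Y=\Phi^cN(c(\bA))$. We know that $X$ has simple head $D=\Phi L(\rho(\bA))$, occurring once.

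The same holds for $Y$. Indeed, up to a character twist, $P=N(c(\bK))$ is the module of \cite[Theorem B]{BK08b}. That theorem says that $\sH_d$ surjects onto $\End_\g(P\otimes V^{\otimes d})$. The parity of $V$ only changes the signs of the generators. So $(U(\g)\otimes\End(V)^{\otimes d})^\g$ maps onto $(\End_\C(P)\otimes\End(V)^{\otimes d})^\g$. As $\End(V)\cong\End(V^*)$ as $\g$-modules, the first and last paragraphs of the proof of Proposition \ref{prop:quot} apply to $\Phi^c$. Thus $\Phi^c$ is a quotient functor. By Step 1, $\Phi^cL(c(\bA))\cong D$, so $Y$ has simple head $D$, occurring once.

Now deform each column by an independent variable. We get modules $X_T,Y_T$ over $T=\C[[t_1,\dots,t_p]]$, defined by the products in \eqref{eq:seg} and Lemma \ref{lem:ind}. Let $K$ be the fraction field of $T$. By (H1), over $K$ we can reorder the segments of $X_T$ from the row reading to the column reading. The product of the segments of the $j$th column maps onto $Z_j$, since a Verma module over $\gl(V_j)$ maps onto its simple quotient. We obtain a surjection $\psi:X_K\to Y_K$.

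The image of $\sH_d\otimes T$ in $\End_T(X_T\oplus Y_T)$ is finite over the complete local ring $T$. So it contains a primitive idempotent $\eta$ belonging to $D$. The $T$-modules $\eta X_T$ and $\eta Y_T$ are free of rank one. They generate $X_T$ and $Y_T$, by Nakayama's lemma. Rescale $\psi$ so that $\psi(\eta X_T)=\eta Y_T$. Then $\psi(X_T)=Y_T$, and we specialize each $t_j$ to $t$ times the value of $\gamma$ on the $j$th column.

\emph{Step 3.} The forms on both modules in Step 2 are nonzero modulo $t$, by Lemma \ref{lem:word} and Step 1. So Lemma \ref{lem:form} and \eqref{eq:grPhi} give
\[
\Phi\gr^iM(\rho(\bA))\cong\Phi^c\gr^iN(c(\bA)).
\]
The direction $c(\gamma)$ is dominant. By the integer case of Theorem \ref{thm:g} and Step 1, the right side is a direct sum of modules $\Phi L(\rho(\bB))$ with $\bB$ standard. The multiplicity of each is the coefficient of $q^{-i}$ in $d^\gamma_{\bA\bB}$. Proposition \ref{prop:quot} and Lemma \ref{lem:word} finish the proof.
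\end{proof}

\subsection{Complex weights}

\begin{proof}[Proof of Theorems \ref{thm:g} and \ref{thm:rc} in general]
It suffices to treat Theorem \ref{thm:rc}. Put $f=\rho(\bA)$. For each coset, $\bK^z$ is a tableau of the kind chosen in \S\ref{ssec:kappa} for $\bA^z$. Let $\Phi_z$ be the functor attached to it, followed by the shift of all $x_a$ by $z$. Let $g$ be an anti-dominant label of a composition factor of $M(f)$, or the row reading of a standard $\bB$ with $d^\gamma_{\bA\bB}\ne0$. By the integer case there are finitely many such $g$. From \eqref{eq:seg}, (H1) and (H2) we get
\[
\mathsf e\,\Phi M_R(g)\cong\bigotimes_z\Phi_zM_R(g^z),
\]
with the tensor product taken over $R$.

The left side is an orthogonal summand of $\Phi M_R(g)$. Its form is nonzero modulo $t$, because $\mathsf e\,\Phi L(g)\neq0$. Give the right side the product form. Diagonalizing the factors shows that its Jantzen filtration is the tensor product filtration. By Lemma \ref{lem:form},
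\[
\mathsf e\,\Phi\gr^iM(g)\cong\bigoplus_{\sum_zi_z=i}\ \bigotimes_z\Phi_z\gr^{i_z}M(g^z).
\]
For $i=0$ this identifies $\mathsf e\,\Phi L(g)$ with $\bigotimes_z\Phi_zL(g^z)$. For $g=f$, the integer case shows that the right side is semisimple, with graded multiplicities $\prod_zd^{\gamma^z}_{\bA^z\bB^z}=d^\gamma_{\bA\bB}$. We conclude by (H2) and Proposition \ref{prop:quot}.
\end{proof}

\section{Graded character formulas for finite $W$-superalgebras}\label{sec:W}

In this section we define Jantzen filtrations for finite $W$-superalgebras, and compute their layers from Theorem \ref{thm:rc}.

\subsection{Deformed standard modules}

Index the basis of $V$ by the boxes of $\el$ in the row reading. Let $\ul\subseteq\mf l$ be the even Levi subalgebras of $\g$ whose blocks are the rows and the pyramids, respectively. Let $\uu$ be the nilradical of $\ul+\mf b$, and let $\underline\theta$ be an integral central element of $\ul$ which is positive on the roots of $\uu$. Take $e$ principal nilpotent in $\ul$, and put $W=U(\g,e)$.

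We use the highest weight theory of \cite[\S\S3.4--3.6]{CW26}. It provides exact induction functors to $W$-modules: $\mc I$ from $U(\mf l,e)$-modules, and $\underline{\mc I}$ from modules over $U(\ul,e)=Z(\ul)$. Induction is transitive.

Let $\bA$ be a complex tableau and $\gamma$ an integer tableau. Let $R_\bA$ be $R$, with $Z(\ul)$ acting as it does on the generator of $M_R(\rho(\bA))$, for the direction $\rho(\gamma)$. The deformed Verma module is $M_R(\bA)=\underline{\mc I}(R_\bA)$. Its reduction $M(\bA)$ has a simple head $L(\bA)$, and $L(\bA)\cong L(\bB)$ if and only if $\bB$ is a row permutation of $\bA$.

Now let $\bA$ be standard and $\gamma$ admissible. Each column of $\bA$ determines a finite-dimensional simple module over a general linear Lie algebra. The $U(\mf l,e)$-module $V(\mf l,\bA)$ is the pullback of their outer tensor product along the Miura transform, and $\Delta(\bA)=\mc I(V(\mf l,\bA))$. The product of the highest weight vectors is a highest weight vector of type $\bA$. It generates $V(\mf l,\bA)$, by \cite[Theorem 7.13]{BK08a}; see \cite[Section 5]{BK08b} for complex entries.

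Twist the module of each column by the multiple of the supertrace which adds $t\gamma$ to its entries. This gives a module $V_R(\mf l,\bA)$, and we put $\Delta_R(\bA)=\mc I(V_R(\mf l,\bA))$. By Nakayama's lemma, $V_R(\mf l,\bA)$ is generated by a highest weight vector $v$ of type $\bA+t\gamma$. So there is a surjection
\begin{equation}\label{eq:onto}
M_R(\bA)\twoheadrightarrow\Delta_R(\bA).
\end{equation}
Both modules are graded by the eigenvalues of $\underline\theta$, with top component $Rv$. Let $\mathrm{top}$ be the projection onto this component. For either module $X_R$, define
\begin{equation}\label{eq:JW}
X_R^i=\{x\in X_R\mid\mathrm{top}(ux)\in t^iRv\ \text{ for all }u\in W\}.
\end{equation}
The images $X^i$ in $X$ form the \emph{Jantzen filtration}. For $e=0$ this is the usual definition. The map \eqref{eq:onto} is an isomorphism on top components, so $M_R(\bA)^i$ is the preimage of $\Delta_R(\bA)^i$. Hence
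\begin{equation}\label{eq:MD}
\gr^iM(\bA)\cong\gr^i\Delta(\bA).
\end{equation}

\begin{thm}\label{thm:W}
Let $\bA$ be a standard complex tableau and let $\gamma$ be admissible.
\begin{enumerate}
\item The layers $\gr^i\Delta(\bA)$ are semisimple, and
\[
\sum_{i\ge0}q^{-i}[\gr^i\Delta(\bA)]=\sum_{\bB\ \mathrm{standard}}d^\gamma_{\bA\bB}\,[L(\bB)].
\]
\item Suppose that the level sets of $\gamma$ are the columns. Then $\Delta(\bA)^i=0$ for $i\gg0$, and $d^\gamma_{\bA\bB}$ is the coefficient of $L_\bB$ in $\Delta_\bA$.
\item Suppose that the level sets of $\gamma$ are the pyramids. Then $\Delta(\bA)/\Delta(\bA)^\infty$ is the parabolic Verma module $\mc I(L(\mf l,\bA))$, where $L(\mf l,\bA)$ is the head of $V(\mf l,\bA)$. Moreover $d^\gamma_{\bA\bB}$ is the coefficient of $L_\bB$ in $L_{A^{(1)}}\otimes\cdots\otimes L_{A^{(r)}}$.
\end{enumerate}
\end{thm}

\subsection{The Backelin functor}

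Let $\zeta$ be a character of $\mf n$ which is non-degenerate on $\mf n\cap\ul$ and zero on $\uu$. For a finite-dimensional $Z(\ul)$-module $E$, let $Y(E)=U(\ul)\otimes_{Z(\ul)\otimes U(\mf n\cap\ul)}(E\otimes\C_\zeta)$ be Kostant's Whittaker module. Write $\Ind$ for parabolic induction from $\ul+\uu$ to $\g$.

We use the equivalence of Losev \cite[Theorem 4.1]{Los12}, in its super version \cite[Theorem 6.11]{CW25}; for arbitrary sign sequences see \cite[\S3.7]{CW26}. It is an equivalence $\mc F$ from the finitely generated $\g$-modules on which $x-\zeta(x)$ acts locally nilpotently for $x\in\mf n$, to the category $\widetilde\cO(\underline\theta)$ of $W$-modules. The latter consists of the finitely generated modules in which each vector is killed by all elements of $W$ of sufficiently large $\underline\theta$-weight. There is an isomorphism $\mc F(\Ind Y(E))\cong\underline{\mc I}(E)$, natural in $E$.

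Let $\cO'$ be the category of finite length $\g$-modules with composition factors in $\cO$. It contains $M_R(f)/t^iM_R(f)$, which we abbreviate to $M_R(f)/t^i$.

\begin{prop}\label{prop:W}
There is an exact functor $\WW$ from $\cO'$ to $W$-modules with the following properties, for every tableau $\bB$ with $L(\rho(\bB))\in\cO$.
\begin{enumerate}
\item $\WW(M_R(\rho(\bB))/t^i)\cong M_R(\bB)/t^i$ as $W\otimes R$-modules.
\item $\WW L(\rho(\bB))$ is $L(\bB)$ if $\bB$ is anti-dominant, and is zero otherwise.
\item If $\bB$ is anti-dominant, then $\WW(M(\rho(\bB))^\vee)$ has socle $L(\bB)$.
\end{enumerate}
\end{prop}

\begin{proof}
The functor is that of Backelin \cite{Bac97}, followed by $\mc F$; compare \cite{CCM23}. Let $X$ lie in the analogue of $\cO'$ for $\ul$. Let $\Gamma_0X$ consist of the vectors in the product of the generalized weight spaces of $X$ which are killed by a power of $\ker\zeta\subset U(\mf n\cap\ul)$. We use the following results of Kostant \cite{Kos78}.

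The functor $\Gamma_0$ is exact. (The vanishing of higher $\zeta$-twisted homology passes from $\cO$ to $\cO'$ by induction on length.) We have $\Gamma_0X\cong Y(E)$, where $E$ is the space of Whittaker vectors. This space is one-dimensional for a Verma module, and then $Y(E)$ is simple. It is zero for a simple module whose highest weight is not anti-dominant.

For $M\in\cO'$, put $\Gamma M=\bigoplus_c\Gamma_0(M_c)$, where the $M_c$ are the generalized eigenspaces of $\underline\theta$. This is an exact functor to $\g$-modules. It satisfies
\[
\Gamma(\Ind X)\cong\Ind\Gamma_0X,\qquad(\Gamma M)^{\uu}=\Gamma_0(M^{\uu}).
\]
The first identity holds because $\Gamma_0$ commutes with tensoring by finite-dimensional modules. The second holds because $\uu$-invariance can be tested on each weight component.

Put $g=\rho(\bB)$, and let $L_0(g)$ be the simple $\ul$-module of highest weight $\mu_g$. The module $\Gamma L(g)$ is generated by its $\uu$-invariants $\Gamma_0L_0(g)$, and every nonzero submodule meets them. So it is simple if $g$ is anti-dominant, and zero otherwise. In particular $\Gamma$ takes values in modules of finite length, and we can put $\WW=\mc F\circ\Gamma$.

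By exactness, the Whittaker vectors attached to the deformed $\ul$-Verma module modulo $t^i$ form a free $R/t^i$-module of rank one. As a $Z(\ul)$-module it is $R_\bB/t^i$. This proves (1), and (2) follows. For anti-dominant $g$ the $\ul$-Verma module is simple, so $(M(g)^\vee)^{\uu}=L_0(g)$. Hence every nonzero submodule of $\Gamma(M(g)^\vee)$ contains $\Gamma_0L_0(g)$, which proves (3).
\end{proof}

\subsection{The layers of standard modules}

\begin{proof}[Proof of Theorem \ref{thm:W}]
Put $f=\rho(\bA)$, which is anti-dominant. We first show that $\WW$ carries $M(f)^i$ to $M(\bA)^i$, for $i\ge1$.

By \eqref{eq:JW}, $M_R(\bA)^i/t^iM_R(\bA)$ is the largest submodule of $M_R(\bA)/t^i$ with zero top component. The top component of $M_R(\bA)/t^i$ has dimension $i$, which is the multiplicity of $L(\bA)$. So this is also the largest submodule without the composition factor $L(\bA)$.

On the side of $\g$, the submodule $J=M_R(f)^i/t^iM_R(f)$ is the kernel of the map $M_R(f)/t^i\to M_R(f)^\vee/t^i$ given by the form. It has no factor $L(f)$. Distinct anti-dominant labels in $f+\Z^{n+m}$ are not row permutations of one another, so $\WW J$ has no factor $L(\bA)$. The quotient of $M_R(\bA)/t^i$ by $\WW J$ embeds in $\WW(M_R(f)^\vee/t^i)$. This module is an iterated extension of copies of $\WW(M(f)^\vee)$. By Proposition \ref{prop:W}(3), each of its nonzero submodules contains $L(\bA)$. Hence $\WW J=M_R(\bA)^i/t^iM_R(\bA)$. Taking images modulo $t$ proves the claim.

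Together with \eqref{eq:MD}, this gives $\gr^i\Delta(\bA)\cong\WW\gr^iM(f)$. The restriction of $\WW$ to $\cO$ factors through $\overline\cO$, so (1) follows from Theorem \ref{thm:rc}.

The descriptions of $d^\gamma_{\bA\bB}$ in (2) and (3) are \eqref{eq:two}. It remains to identify $\Delta(\bA)^\infty$, which we do by comparing classes at $q=1$. Identify $[L(\bB)]$ with $L_\bB$, for anti-dominant $\bB$ with $\bB-\bA$ integral. Theorem \ref{thm:g} in a strictly decreasing direction, Proposition \ref{prop:W} and \eqref{eq:pi} give $[M(\sigma\bA)]=\pi(M_{\rho(\sigma\bA)})$ for every column permutation $\sigma$. As in \cite[\S3.6]{CW26}, we have
\[
[\Delta(\bA)]=\sum_\sigma\sgn(\sigma)[M(\sigma\bA)].
\]
This follows from Weyl's formula and \cite[Corollary 6.3]{BK08a} applied to the factors of $\mf l$, and neither requires integer entries. By \eqref{eq:xi1}, $[\Delta(\bA)]=\Delta_\bA$. So in case (2) the layers exhaust $\Delta(\bA)$.

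In case (3), $V_R(\mf l,\bA)$ is the twist of $V(\mf l,\bA)\otimes R$ by a character of $\mf l$. So it maps onto the same twist of $L(\mf l,\bA)\otimes R$. After applying $\mc I$, the kernel of this map has zero top component. Hence $\Delta(\bA)/\Delta(\bA)^\infty$ is a quotient of $\mc I(L(\mf l,\bA))$. Apply the identity $[\Delta(\bB)]=\Delta_\bB$ to $\g$ and to each factor of $\mf l$. By exactness of $\mc I$, it shows that $\mc I(L(\mf l,\bA))$ has class $L_{A^{(1)}}\otimes\cdots\otimes L_{A^{(r)}}$. This is the sum of the classes of the layers, so the quotient map is an isomorphism.
\end{proof}

\subsection{Verma modules}

Suppose that every pyramid has one row. Then standard means anti-dominant, $\Delta(\bA)=M(\bA)$, and $\Delta_\bA$ is the monomial $\Pi_\bA=\pi(M_{\rho(\bA)})$. Every Verma module over $W$ arises in this way. Let $\gamma$ be admissible, with no value shared by two rows. The pieces of $\rho(\bA)$ are then anti-dominant, so $\dc^{\rho(\gamma)}_{\rho(\bA)}=M_{\rho(\bA)}$. Theorem \ref{thm:W}(1) becomes
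\[
\Pi_\bA=\sum_\bB\sum_{i\ge0}q^{-i}\,[\gr^iM(\bA):L(\bB)]\,L_\bB ,
\]
where $\bB$ runs over the anti-dominant tableaux with $\bB-\bA$ integral. For integer entries, this is the $q$-analogue conjectured in \cite[\S1.4]{CW26}.

\begin{ex}
Take $\g=\gl_3$ and two one-row pyramids of lengths $2$ and $1$. We have $M_{110}=\dc_{110}+q^{-1}\dc_{101}+q^{-2}\dc_{011}$, and the label $101$ is not anti-dominant. So the layers of $M(11|0)$ are $L(11|0)$, $0$ and $L(01|1)$. Thus, in contrast with Remark \ref{rem:rad}, the radical filtration of a Verma module over $W$ need not give the $q$-analogue.
\end{ex}

\end{document}
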